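\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\ssec}{\subsection}
\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\Qb}{\ol{\mathbb Q}}
\newcommand{\Ql}{\ol{\mathbb Q}_\ell}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\Fr}{\on{Frob}}
\newcommand{\End}{\on{End}}
\newcommand{\can}{{\on{can}}}

\title[On motives attached to cusp forms]
{On the motives attached to cusp forms \\ over function fields}
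\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\ssec{}

Let $X$ be a smooth projective geometrically connected curve over $k=\FF_q$,
and let $K$ be its function field. In \cite{Laf}, L.~Lafforgue matched the cuspidal
automorphic representations of $GL_r$ over $K$ with the irreducible
$r$-dimensional $\ell$-adic representations of the Galois group of $K$.
In the picture proposed by Langlands \cite{Lan}, a cusp form should correspond to
a pure motive, and the $\ell$-adic representations should be its realizations.
In this paper we construct these motives, for all $r$, and with no condition on
the ramification or on the characteristic.

\medskip

Namely, let $\sigma$ be an irreducible $\ell$-adic representation of the Galois
group of $K$, with determinant of finite order. We show that there exist a smooth
projective variety $Z$ over $K$, an integer $m$, and an algebraic cycle on
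$Z\times Z$ with coefficients in $\Qb$, which acts on $H^*(Z_{\ol K},\Ql)(m)$
as a projector {\it with image $\sigma$}. The same cycle cuts out the companions
of $\sigma$ for all primes different from the characteristic.

\ssec{}

What follows from \cite{Laf} is that $\sigma$ {\it occurs} in the cohomology of some
variety. To pass from there to an algebraic projector one normally assumes the
Tate conjecture, cf. the introduction to \cite{Laf2} and Appendix E of \cite{Dr3}.

When a cusp form contributes to the cohomology of a smooth proper moduli space on
which the Hecke algebra acts, one can use Hecke correspondences instead. This
applies to the modular curves of \cite{Dr1} and to the varieties of \cite{LRS},
but it requires local components in the discrete series. (Hecke correspondences
also give Scholl's motives for classical modular forms \cite{Sch}.) For a general
cusp form one has to compactify the stack of shtukas, and then the Hecke
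correspondences are under control only modulo the cohomology of the boundary.
The intersection motive of the stack of shtukas has been defined in \cite{RS}, as an
object of a triangulated category, but that construction does not split off
individual cusp forms.

\medskip

Our motives are those of Grothendieck: the projector is idempotent modulo
homological equivalence. We do not claim that it lifts to an idempotent modulo
rational equivalence, or that the motive is unique.

\ssec{}

The proof goes as follows.

\medskip

First, we work over $X\times X$, and we use Drinfeld's partial Frobenius along the
second factor in place of the Hecke operators. It, too, extends to the
compactification only as a correspondence, which acts on the boundary cohomology
in an unknown way. But whatever this action is, it is a Weil structure in the
second variable wherever it is invertible. So, once the second variable is
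integrated out, its non-zero eigenvalues are Frobenius eigenvalues on the
cohomology of a curve, with coefficients in finitely many Weil sheaves.

\medskip

Secondly, we integrate over a cover of the second factor, rather than over the
factor itself. A monodromy computation shows that for a suitable Artin--Schreier cover
the sheaf $\sigma^\vee$ has a simple Frobenius eigenvalue, which is shared by none
of the other sheaves. The projector onto the corresponding eigenspace is a
polynomial in an algebraic correspondence. Its image is what accompanied
$\sigma^\vee$ in the first variable.

\medskip

Finally, we arrange that $\sigma^\vee$ is accompanied by exactly one copy of a twist
of $\sigma$. This is done using Lafforgue's description of the cohomology modulo
negligible representations. A smooth compactification is available for reduced
levels, so we carry out the construction on a Galois cover of $X$, equivariantly.

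\ssec{}

In Sect.~\ref{conjecture} we state the results. In Sect.~\ref{strategy} we reduce
them to two assertions about objects that we call Frobenius modules,
Theorems \ref{extraction} and \ref{kernel}. Sect.~\ref{monodromy} contains the
monodromy computation. Theorem \ref{extraction} is proved in
Sect.~\ref{projectors}, and Theorem \ref{kernel} in Sect.~\ref{shtukas}.

\ssec{Conventions} \label{conventions}

We let $p$ be the characteristic of $k$. We fix a prime $\ell\neq p$, an embedding
$\Qb\subset\Ql$, and an isomorphism $\Ql\simeq{\mathbb C}$, to which weights of
sheaves refer.

For a field $L$ we denote by $G_L$ its absolute Galois group. Representations are
continuous, finite-dimensional and over $\Ql$. If $L$ is the function field of a
curve, they are assumed unramified almost everywhere. For a scheme or stack $Y$
over $L$ we write $H^*(Y)$, or $H^*(Y/L)$, for $\oplus_i H^i(Y_{\ol L},\Ql)$, and
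similarly with compact supports.

Frobenius elements are geometric. For $c\in\Ql^\times$ we denote by $c^{\deg}$ the
rank one Weil sheaf on $\on{Spec}(k)$ on which Frobenius acts by $c$, as well as
its pull-backs. It is an \'etale sheaf when $c$ is an $\ell$-adic unit.

By a {\it smooth proper stack} we mean a smooth proper algebraic stack of pure
dimension, which is a quotient of an algebraic space by a linear algebraic group,
and is Deligne--Mumford on a dense open substack. The cohomology of such stacks
satisfies the K\"unneth formula and Poincar\'e duality, and the pull-back of an
algebraic class to a smooth variety is algebraic, cf. \cite{Laf}, Appendix A,
and \cite{EG}. All cycles have coefficients in $\Qb$.

\section{The conjecture} \label{conjecture}

\ssec{}

Let $L$ be a field containing $k$. A {\it motive} over $L$ is a triple $M=(Z,e,m)$,
where $Z$ is a smooth projective $L$-scheme of pure dimension, $m\in\ZZ$, and $e$ is a
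cycle of dimension $\dim(Z)$ on $Z\times Z$ that acts on $H^*(Z)$ as an idempotent.
Its realization is $H(M)=e\cdot H^*(Z)(m)$.

We call a representation of $G_L$ {\it motivic} if it is isomorphic to $H(M)$ for
some $M$. Note that passing to subquotients is not allowed. In view of
\cite{Laf}, Th\'eor\`eme VI.9, the existence of motives for cusp forms amounts
to the following:

\begin{conj} \label{main conjecture}
Every irreducible representation of $G_K$ whose determinant has finite order
is motivic.
\end{conj}

Recall that a $q$-{\it Weil number} of weight $w\in\ZZ$ is an algebraic number $c$,
such that $q^jc$ is an algebraic integer for some $j$, and all complex absolute
values of $c$ equal $q^{w/2}$. These numbers form a group. We will prove:

\begin{thm} \label{main}
A semisimple representation of $G_K$ is motivic if and only if, for almost all
closed points $x\in X$, the eigenvalues of $\Fr_x$ are $q^{\deg(x)}$-Weil numbers.
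\end{thm}

The representations in Conjecture \ref{main conjecture} satisfy this condition, with
weight $0$, by \cite{Laf}, Th\'eor\`eme VII.6. Hence the theorem implies the conjecture.

\ssec{}

We record some formal properties of motivic representations.

\begin{lem} \label{formal}
{\em (1)} The class of motivic representations contains those with finite image. It is
stable under direct sums, tensor products, Tate twists, extension of the ground
field, and induction from finite separable extensions.

\smallskip

\noindent{\em (2)} If $c$ is a $q$-Weil number, then $c^{\deg}$ is motivic.

\smallskip

\noindent{\em (3)} A representation of $G_K$ that is motivic over the perfect closure
of $K$ is motivic over $K$.
\end{lem}

\begin{proof}
Point (1) is standard.

For (2) we follow \cite{Mi}, Sect. 2. After a Tate twist, $c$ is an algebraic integer
of weight $w\geq 1$. Let $b$ be a $w$-th root of $c$. By Honda--Tate theory
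\cite{Ta}, $b$ is a Frobenius eigenvalue on $H^1$ of an abelian variety over $k$.
Moreover, Frobenius is semisimple on $H^1$, and its commutant is spanned by the
endomorphisms of the variety. So the endomorphism algebra, tensored with $\Qb$,
contains a projector onto a $b$-eigenline. It remains to take the $w$-th tensor power.

In (3), the motive is defined over $K^{1/q^s}$ for some $s$. We transport it to $K$
along the isomorphism $x\mapsto x^{q^s}$. This does not change the representation,
since the absolute Frobenius of $K$ induces the identity on $G_K$.
\end{proof}

\begin{lem} \label{KM}
Let $Z$ be smooth and projective over $L$, and let $\gamma$ be a cycle of dimension
$\dim(Z)$ on $Z\times Z$. The characteristic polynomial of $\gamma$ on $H^i(Z)$ has
coefficients in $\Qb$, and it depends neither on $\ell$ nor on the embedding
$\Qb\subset\Ql$. Every generalized eigenspace of $\gamma$ on $H^*(Z)$ is motivic.
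\end{lem}

\begin{proof}
By spreading out and specializing, we may assume in the first assertion that $L$
is finite. The trace on $H^i$ of a cycle with rational coefficients is then rational
and independent of $\ell$, by \cite{KM}, Theorem 2. We apply this, by linearity,
to the powers of $\gamma$. The second assertion follows, since the projector in
question is a polynomial in $\gamma$ with coefficients in $\Qb$.
\end{proof}

\begin{cor}
Let $\sigma$ be as in Conjecture \ref{main conjecture}. There is a triple $(Z,e,m)$ over
$K$ such that for every prime $\ell'\neq p$ and every embedding
$\Qb\to\Qb_{\ell'}$, the cycle $e$ acts on $H^*(Z_{\ol K},\Qb_{\ell'})(m)$ as a
projector onto the corresponding companion of $\sigma$.
\end{cor}

\begin{proof}
Take $(Z,e,m)$ from Theorem \ref{main}. By Lemma \ref{KM}, in each of these cohomology
theories the eigenvalues of $e$ are $0$ and $1$. Let $n=\dim H^*(Z)$, and replace $e$
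by $P(e)$, where $P\equiv 0\bmod t^n$ and $P\equiv 1\bmod (t-1)^n$. Then $e$ is
idempotent in all of them.

Apply Lemma \ref{KM} to the composition of $e$ with Frobenius on the closed fibers of a
model of $Z$. It shows that the images of $e$ have the same Frobenius polynomials as
$\sigma$ at almost all points. The companions are irreducible
(\cite{Laf}, Th\'eor\`eme VII.6), so we conclude by Chebotarev's theorem.
\end{proof}

\section{Strategy of the proof} \label{strategy}

\ssec{}

The ``only if'' part of Theorem \ref{main} follows from the Weil conjectures.
The converse will be deduced from the next statement, in which the twist is
left undetermined.

\begin{thm} \label{up to twist}
Let $\sigma$ be a geometrically irreducible representation of $G_K$. Then
$\sigma\otimes b^{\deg}$ is motivic for some $\ell$-adic unit $b$.
\end{thm}

Indeed, let $\sigma$ satisfy the condition of Theorem \ref{main}. We may assume that it
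is irreducible. Then it is induced from a geometrically irreducible representation
of $G_{Kk'}$, for a finite extension $k'$ of $k$, and the latter representation
satisfies the same condition. By Lemma \ref{formal}(1), we may therefore assume that
$\sigma$ is geometrically irreducible.

Let $b$ be as in Theorem \ref{up to twist}. For almost all $x$, the number $b^{\deg(x)}$
is a ratio of two $q^{\deg(x)}$-Weil numbers. Hence $b$ is a $q$-Weil number, and
$\sigma$ is motivic by Lemma \ref{formal}(2).

\ssec{Frobenius modules} \label{modules}

Let $L$ be a perfect field containing $k$. For a $k$-scheme $T$ we denote by $F$ the
$L$-linear endomorphism $\Fr_T\times\on{id}$ of $T_L$. It is a universal
homeomorphism, so $F^*$ is an auto-equivalence of the category of sheaves. Let $B$ be
a smooth projective geometrically connected curve over $k$, and let
$\eta=\on{Spec}L(B)$ be the generic point of $B_L$.

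A {\it Frobenius module} is a pair $(H,\Phi)$, where $H$ is a representation of
$G_\eta$, and $\Phi:F^*H\to H$ is a morphism, not necessarily invertible. These pairs
form an abelian category, all of whose objects have finite length. For example, if
$\tau$ is a representation of $G_L$ and $A$ is a lisse sheaf on a dense open subset of
$B$, then $\tau\boxtimes A$ carries a canonical isomorphism $\Phi_\can$.

We say that $(H,\Phi)$ is {\it algebraic} if $H=H^*(Y)$ for a smooth proper stack $Y$
over $\eta$, and $\Phi$ is induced by a cycle of dimension $\dim(Y)$ on
$Y\times_\eta F^*Y$.

\medskip

Let $(H,\Phi)$ be a simple Frobenius module with $\Phi\neq 0$; we will call such
modules {\it invertible}. The image of $\Phi$ is a submodule, so $\Phi$ is an
isomorphism. The socle of the representation $H$ is then also a submodule. Thus $H$ is
semisimple, and so is its restriction to $\ol L(B)$.

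We say that $(H,\Phi)$ {\it descends} if all irreducible constituents of this
restriction are pulled back from $\ol k(B)$. Pull-back from $\ol k(B)$ to $\ol L(B)$
is fully faithful. Therefore, in this case $(H,\Phi)|_{\ol L(B)}$ comes from a lisse
Weil sheaf on a dense open subset of $B$, which we denote by $\ol H$.

\begin{defn} \label{isolates}
A Frobenius module {\em isolates} an irreducible representation $\tau$ of $G_L$ if there
exist a geometrically irreducible lisse sheaf $A$ on a dense open subset of $B$, and
$c\in\Ql^\times$, such that the following holds for its composition factors, counted
with multiplicity:

\smallskip

\noindent{\em (a)} All invertible factors descend.

\smallskip

\noindent{\em (b)} One factor is isomorphic to $(\tau\boxtimes A,c\,\Phi_\can)$. For
every other invertible factor $H'$, the Weil sheaf $A\otimes c^{\deg}$ is not a
constituent of $\ol{H'}$.
\end{defn}

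\begin{thm} \label{extraction}
If an algebraic Frobenius module isolates $\tau$, then $\tau\otimes b^{\deg}$ is motivic
over $L$ for some $\ell$-adic unit $b$.
\end{thm}

\begin{thm} \label{kernel}
Let $L$ be the perfect closure of $K$, and let $B=X$. Let $\sigma$ be a geometrically
irreducible representation of $G_K=G_L$ of dimension $r\geq 2$. Then some algebraic
Frobenius module isolates $\sigma\otimes\chi\otimes b^{\deg}$, for a character $\chi$ of
finite order and an $\ell$-adic unit $b$.
\end{thm}

Together with Lemma \ref{formal}(1) and (3), these two theorems give
Theorem \ref{up to twist} for $r\geq 2$. For $r=1$ it follows from class field theory,
since a constant twist of $\sigma$ then has finite order.

\section{The monodromy argument} \label{monodromy}

\ssec{}

In this section a {\it simple sheaf} on $B$ is a Weil sheaf which is either punctual and
irreducible, or of the form $j_*J$, where $J$ is an irreducible lisse Weil sheaf on a
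dense open subset. A {\it cover} is a finite generically \'etale map $h:C\to B$, where
$C$ is a smooth projective curve over $k$, not necessarily geometrically connected.

\begin{prop} \label{separation}
Let $S\subset B$ be a finite set of closed points, and let $A,J_1,\dots,J_n$ be simple
sheaves, lisse outside $S$. Assume that $A$ is not punctual, that it is geometrically
irreducible, and that no $J_i$ is isomorphic to $A$. Then there exist a cover
$h:C\to B$, \'etale over $S$, and $\lambda\in\Ql^\times$, such that $\lambda$ is a
Frobenius eigenvalue of algebraic multiplicity one on $H^*(C_{\ol k},h^*A)$, and is not a
Frobenius eigenvalue on any $H^*(C_{\ol k},h^*J_i)$.
\end{prop}

Note that $J_i$ is allowed to be a non-trivial constant twist of $A$. The proof uses the
method of moments of Larsen and Katz, cf. \cite{Ka}.

\ssec{Two reductions}

Every simple sheaf is a constant twist of an \'etale sheaf with determinant of finite
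order (\cite{De}, Sect. 1.3), and the latter is pure of weight $0$ on its lisse locus
(\cite{Laf}, Th\'eor\`eme VII.6). Twisting all our sheaves by the same constant, we
may assume that $\det(A)$ has finite order. The eigenvalues coming from $A$ are then
$\ell$-adic units. If $J_i$ is a twist of an \'etale sheaf by a non-unit, none of its
eigenvalues is a unit, and we may discard it. So all our sheaves are now \'etale.

\medskip

If $p=2$, we may assume moreover that $A$ is not geometrically self-dual. Indeed,
choose a closed point $z_0\notin S$, and a function $f_0$ whose only pole is at $z_0$
and has odd order. The Witt vector $(f_0,0)$ defines a $\ZZ/4$-cover $B_0\to B$,
totally ramified at $z_0$ and \'etale elsewhere. Let $\theta$ be the rank one sheaf given
by a faithful character of $\ZZ/4$. We replace $S$ by $S\cup\{z_0\}$, the sheaf $A$ by
$A\otimes\theta$, and the list of the $J_i$ by that of all $J_i\otimes\theta^j$, together
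with $A\otimes\theta^j$ for $j\neq 1$ in $\ZZ/4$.

The action of the inertia group at $z_0$ shows that the new data satisfy the assumptions,
and that $A\otimes\theta$ is not geometrically self-dual. If $C$ solves the new problem,
then $C\times_BB_0$ is smooth and solves the old one.

\ssec{A family of covers}

Choose a closed point $z\notin S$, a large integer $\nu$ prime to $p$, and a function
$s_0$ whose only pole is at $z$ and has order $\nu$. Let $T$ be the affine space
$$s_0+H^0(B,\cO((\nu-1)z))$$
over $k$, and let $s$ be the universal function on $(B-z)\times T$. Fix a non-trivial
character $\psi$ of $\FF_p$, and let $\cL_\psi$ be the Artin--Schreier sheaf.

For $J\in\{A,J_1,\dots,J_n\}$ and $a\in\FF_p^\times$ set
$$V(J,a)=\oplus_i\, R^i\on{pr}_{T\,!}\bigl(J\otimes\cL_\psi(as)\bigr),$$
and let $V(J,0)$ be the geometrically constant sheaf with fiber $H^*(B_{\ol k},J)$.
Let $T^\circ\subset T$ be a dense open subset on which all these sheaves are lisse.

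If $J$ is punctual or $a=0$, the geometric monodromy of $V(J,a)$ is finite. In the
remaining cases $J\otimes\cL_\psi(as)$ is totally wild at $z$ on every fiber. Hence only
$i=1$ contributes, and every stalk of $V(J,a)$ is pure, of weight one more than that of
$J$, by \cite{De}, 3.2.3. By the Euler--Poincar\'e formula, the dimension of these
stalks is constant, and it grows linearly with $\nu$. In particular, all the $V(J,a)$ are
geometrically semisimple on $T^\circ$ (\cite{De}, 3.4.1).

\medskip

Put $V=V(A,1)$, and let $W$ be the sum of all the other $V(J,a)$. For a closed point
$t\in T^\circ$, let $C_t$ be the smooth projective curve $y^p-y=s_t$ over $k(t)$.
Regarded as a $k$-scheme, it is a cover of $B$, \'etale outside $z$. The Frobenius
eigenvalues on $H^*(C_t\otimes_k\ol k,h^*J)$ are the $\deg(t)$-th roots of the
eigenvalues of $\Fr_t$ on $\oplus_aV(J,a)$, with the same multiplicities.

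Thus it suffices to find $t$ such that
\begin{equation} \label{good}
\text{$\Fr_t$ has distinct eigenvalues on $V$, none of which occurs on $W$.}
\end{equation}

\begin{lem} \label{moments}
Assume that $\nu$ is large enough.

\smallskip

\noindent{\em (1)} The geometric monodromy group of $V$ contains $SL(V)$.

\smallskip

\noindent{\em (2)} Let $J$ be a geometrically irreducible constituent of one of our
non-punctual sheaves, and let $a\neq 0$. The space of geometric invariants in
$\End(V)\otimes\End(V(J,a))$ is one-dimensional, unless $a=1$ and $J\simeq A$
geometrically, or $a=-1$ and $J\simeq A^\vee$ geometrically.
\end{lem}

\begin{proof}
The assertions are geometric. So we may extend $k$ and twist, and assume that $J$ is
defined over $k$ and has weight $0$. Let $k_m$ be the extension of $k$ of degree $m$.
Put $Q=|k_m|$ and $\psi_m=\psi\circ\on{Tr}_{k_m/\FF_p}$. Let $t_J$ be the trace function
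of $J$ on $(B-z)(k_m)$; it is bounded independently of $m$. For a function $f$ on this
set and $s\in T(k_m)$, put
$$R_s(f,a)=Q^{-1/2}\sum_xf(x)\,\psi_m(as(x)).$$
Then $-R_s(t_J,a)$ is the trace function of the weight $0$ twist of $V(J,a)$. It is
bounded on all of $T(k_m)$, and the complex conjugate of $R_s(t_J,a)$ is
$R_s(\ol{t_J},-a)$.

By Riemann--Roch, $H^0(B,\cO((\nu-1)z))\otimes k_m$ surjects onto the functions on any
$8$ points of $(B-z)(k_m)$. Hence, for at most $8$ points $x_i$ and
$a_i\in\FF_p^\times$, the average of $\psi_m(\sum a_is(x_i))$ over $s\in T(k_m)$ is $1$
if the divisor $\sum a_i[x_i]$ vanishes modulo $p$, and is $0$ otherwise. In the first
case each point occurs at least twice.

Now take $2d$ bounded functions $f_i$, with $d\leq 4$, and expand the product of the
$R_s(f_i,a_i)$. There are $O(Q^{d-1})$ tuples $(x_i)$ with fewer than $d$ distinct
entries. Therefore, the average of the product equals
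\begin{equation} \label{Wick}
\sum\ \prod_{\{i,j\}}\Bigl(Q^{-1}\sum_xf_i(x)f_j(x)\Bigr)+O(Q^{-1}),
\end{equation}
where the sum is over the partitions of $\{1,\dots,2d\}$ into pairs $\{i,j\}$ with
$a_i+a_j=0$. By \cite{De}, as $m\to\infty$, the quantity $Q^{-1}\sum|t_J|^2$ tends to $1$,
while $Q^{-1}\sum t_J\ol{t_{J'}}$ tends to $0$ if $J$ and $J'$ are geometrically
irreducible of weight $0$ and not geometrically isomorphic.

\medskip

Apply \eqref{Wick} to four copies of $(t_A,1)$ and four copies of $(\ol{t_A},-1)$.
Two copies of the same kind can be paired only if $p=2$. In that case the corresponding
factor tends to $0$, because $A$ is not geometrically self-dual. So the limit is $4!=24$.

Next apply \eqref{Wick} to $(t_A,1)$, $(\ol{t_A},-1)$, $(t_J,a)$, $(\ol{t_J},-a)$.
Outside the two exceptional cases of (2), the limit is $1$.

These limits do not change if $T$ is replaced by $T^\circ$. For a lisse sheaf of weight
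$0$ on $T^\circ$, the average of its trace function is, up to $O(Q^{-1/2})$, the trace of
the $m$-th power of Frobenius on the geometric invariants. The eigenvalues there have
absolute value $1$. So, if the averages converge, their limit is the dimension of the
space of invariants. This proves (2). It also shows that the invariants in
$(V\otimes V^\vee)^{\otimes 4}$ have dimension $24$.

Point (1) now follows from the theorem of Guralnick and Tiep (\cite{GT}, Theorem 1.4):
if $\dim(V)\geq 5$, a closed subgroup of $GL(V)$ with reductive identity component, whose
invariants in $(V\otimes V^\vee)^{\otimes 4}$ have dimension $24$, contains $SL(V)$.
\end{proof}

\ssec{End of the proof of Proposition \ref{separation}}

Let $\mathbf G$ be the geometric monodromy group of $V\oplus W$. Its Lie algebra is
reductive. By Lemma \ref{moments}(1), it has a unique simple ideal $\mathfrak h$ that maps
isomorphically onto $\mathfrak{sl}(V)$. Let $\mathbf H$ be the corresponding connected
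normal subgroup of $\mathbf G$.

Suppose that $\mathbf H$ acts non-trivially on a summand $V(J,a)$ of $W$. Then $J$ is not
punctual, $a\neq 0$, and $\mathbf H$ acts non-trivially on $V(J',a)$ for some geometrically
irreducible constituent $J'$ of $J$. Both $\End(V)$ and $\End(V(J',a))$ then contain the
self-dual $\mathbf G$-module $\Ql\oplus\mathfrak h$. So we are in one of the exceptional
cases of Lemma \ref{moments}(2). As $J$ is simple, there are two possibilities:

\smallskip

\noindent(i) $a=1$ and $J\simeq A\otimes c^{\deg}$. Here $c\neq 1$ by assumption, and
$V(J,a)\simeq V\otimes c^{\deg}$.

\smallskip

\noindent(ii) $a=-1$ and $J$ is a constant twist of $A^\vee$. By Poincar\'e duality,
$V(J,a)\simeq V^\vee\otimes c'{}^{\deg}$ for some $c'$.

\medskip

Fix $g\in\pi_1(T^\circ)$ lying over the Frobenius element of $G_k$. The elements of the
coset $\mathbf Hg$ act on $V$ by arbitrary matrices of determinant $\det(g|V)$. If such an
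element has eigenvalues $\alpha_j$ on $V$, each of its eigenvalues on $W$ either belongs
to a fixed finite set, or equals some $c\,\alpha_j$ with $c$ as in (i), or equals some
$c'/\alpha_j$ with $c'$ as in (ii). Since $c\neq 1$ and $\dim(V)\geq 5$, general
$\alpha_j$ with the given product are distinct from each other and from all these numbers.

Consider the discriminant of the characteristic polynomial on $V$, multiplied by the
resultant of the characteristic polynomials on $V$ and on $W$. We have shown that this
function does not vanish identically on $\mathbf Gg$. By Zariski density, it does not
vanish identically on $\pi_1(T^\circ)$. The locus where it is non-zero is open and stable
under conjugation, so by Chebotarev's theorem it contains some $\Fr_t$. This gives
\eqref{good}. \qed

\section{Algebraic projectors} \label{projectors}

In this section we prove Theorem \ref{extraction}. Let $(H,\Phi)$, with $H=H^*(Y)$, be an
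algebraic Frobenius module that isolates $\tau$. Let $A$ and $c$ be as in
Definition \ref{isolates}.

\ssec{}

We begin by replacing $Y$ by a variety fibered over $B_L$.

\begin{lem} \label{model}
There exist an integer $s\geq 0$, a smooth projective $L$-scheme $Z$ of pure dimension, a
flat morphism $f:Z\to B_L$ whose generic fiber $Z_\eta$ is smooth, and a surjective
generically finite morphism $a:Z_\eta\to(F^s)^*Y$.
\end{lem}

\begin{proof}
Let $Y_i$ be a connected component of $Y$. By \cite{EHKV}, Theorem 2.7, and Chow's lemma,
there is an integral projective $B_L$-scheme whose generic fiber maps onto $Y_i$,
generically finitely. We apply to it de Jong's theorem on alterations, in the relative form
of \cite{IT}, Theorem 3.5. This gives a regular integral projective alteration $Z_i$, whose
map to $B_L$ factors through a regular curve $B_i$, finite over $B_L$, in such a way that
the generic fiber of $Z_i\to B_i$ is smooth.

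Put $E=L(B)$. Since $L$ is perfect, $[E^{1/p}:E]=p$. Hence the function field of $B_i$ is a
separable extension of $E^{1/p^{n_i}}$ for some $n_i$, and the generic fiber of $Z_i$ is
smooth over $E^{1/p^{n_i}}$. We can increase $n_i$ by $j$ by replacing $\cO_{Z_i}$ with
$\cO_{Z_i}^{1/p^j}$; the resulting scheme is regular and finite over $Z_i$. So we may assume
that $p^{n_i}=q^s$ for all $i$. The extension $E\subset E^{1/q^s}$ is the one given by
$F^s:\eta\to\eta$, and we take $Z$ to be the disjoint union of the $Z_i$.
\end{proof}

Applying $(F^s)^*$ to $(H,\Phi)$ does not change its invertible composition factors, so we
may assume that $s=0$. The composition $a_*a^*$ is multiplication by the degree $\delta$ of
$a$, which is a locally constant function on $Y$ with positive rational values. The map
$$a^*\circ\Phi\circ F^*(\delta^{-1}a_*):F^*H^*(Z_\eta)\to H^*(Z_\eta)$$
is induced by a cycle $\Gamma_\eta$ on $Z_\eta\times F^*Z_\eta$, cf.
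Sect.~\ref{conventions}. It makes $H^*(Z_\eta)$ the direct sum of $(H,\Phi)$ and a module
with $\Phi=0$. Therefore, we may assume that $Y=Z_\eta$.

\ssec{}

Let $\Gamma$ be the closure of $\Gamma_\eta$ in
$$Z\times_{B_L}F^*Z=\{(z,z')\in Z\times_LZ\ |\ F(f(z))=f(z')\}.$$
It is a cycle of dimension $\dim(Z)$. Let $p_1,p_2$ be the two projections of this fiber
product to $Z$. Since $Z$ is smooth, the class of $\Gamma$ is a morphism
$p_2^*\Ql\to p_1^!\Ql$. Taking direct images, we obtain a morphism
$$\Phi:F^*\cK\to\cK,\qquad \cK=Rf_*\Ql,$$
which extends the given one at $\eta$. The endomorphism that it induces on
$H^*(B_{\ol L},\cK)=H^*(Z)$ is the action of $\Gamma$, viewed as a correspondence on $Z$.

\medskip

Let $S$ be the finite set of closed points of $B$ above which $f$ is not everywhere smooth.
Let $h:C\to B$ be a cover, \'etale over $S$, and put $Z_C=Z\times_BC$. Near each of its
points, $Z_C$ is either \'etale over $Z$ or smooth over $C_L$. So it is smooth and projective
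over $L$. The flat pull-back of $\Gamma$ is a cycle $\Gamma_C$ on
$Z_C\times_{C_L}F^*Z_C$. Denote by $\gamma$ the corresponding endomorphism of $H^*(Z_C)$.

As above, $\Gamma_C$ defines a morphism $F^*h^*\cK\to h^*\cK$. Over the locus where $h$ is
\'etale, it agrees with $h^*\Phi$. Near the remaining points the cohomology sheaves of
$\cK$ are lisse. Hence the two morphisms induce the same map on each perverse cohomology
sheaf ${}^p\!H^j(h^*\cK)=h^*\,{}^p\!H^j(\cK)$. We obtain a spectral sequence
\begin{equation} \label{spectral}
H^i\bigl(C_{\ol L},h^*\,{}^p\!H^j(\cK)\bigr)\Rightarrow H^{i+j}(Z_C),
\end{equation}
compatible with $G_L$, in which $\gamma$ corresponds to the endomorphism induced by $\Phi$.

\ssec{}

Consider the category of pairs $(P,\Phi)$, where $P$ is a perverse sheaf on $B_L$ and
$\Phi:F^*P\to P$ is a morphism. Choose a composition series of
$\oplus_j\,{}^p\!H^j(\cK)$ in this category. Its factors do not depend on $C$, and they
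are lisse above the closed points of $B-S$.

As in Sect.~\ref{modules}, for a simple pair either $\Phi=0$, or $\Phi$ is an isomorphism
and $P$ is semisimple. In the latter case the punctual part of $P$ is stable under $\Phi$.
So the factors are of three kinds:

\smallskip

\noindent(1) $\Phi=0$. Then $\Phi$ induces zero on $H^*(C_{\ol L},h^*P)$.

\smallskip

\noindent(2) $\Phi$ is an isomorphism and $P$ is punctual. The support of $P$ in
$B(\ol L)$ is a finite set permuted by $F$, so it consists of $\ol k$-points. Hence, over
$\ol L$, the pair comes from a punctual Weil sheaf on $B$.

\smallskip

\noindent(3) $P$ is the intermediate extension of an invertible composition factor $H'$ of
$(H,\Phi)$, and each such factor arises once in this way. By condition (a), over $\ol L$ the
pair comes from the Weil sheaf $j_*\ol{H'}$, up to a shift.

\smallskip

In cases (2) and (3), the space $H^*(C_{\ol L},h^*P)$ is the cohomology of $C_{\ol k}$ with
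coefficients in the pull-back of the Weil sheaf in question, and $\Phi$ acts on it as
Frobenius.

\medskip

Let $P_0$ be the factor corresponding to $(\tau\boxtimes A,c\,\Phi_\can)$. Let
$J_1,\dots,J_n$ be the simple constituents of the Weil sheaves attached to all the other
factors of kinds (2) and (3). By condition (b), none of them is isomorphic to
$j_*A\otimes c^{\deg}$. Apply Proposition \ref{separation} to $j_*A\otimes c^{\deg}$, the
$J_i$ and $S$, and let $C$ and $\lambda$ be the resulting cover and eigenvalue.

Passing to generalized $\lambda$-eigenspaces is exact, and it kills the cohomology of every
factor except $P_0$. For the latter,
$$H^*(C_{\ol L},h^*P_0)\simeq\tau\otimes H^*(C_{\ol k},h^*j_*A).$$
Here $G_L$ acts on the second factor through $G_k$, and $\Phi$ acts on it as $c$ times
Frobenius. The generalized $\lambda$-eigenspace is therefore
$\tau\otimes(\lambda/c)^{\deg}$, and it lies in a single cohomological degree.

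By \eqref{spectral}, the generalized $\lambda$-eigenspace of $\gamma$ on $H^*(Z_C)$ is
isomorphic to $\tau\otimes(\lambda/c)^{\deg}$. It is motivic by Lemma \ref{KM}.
Theorem \ref{extraction} is proved. \qed

\section{Construction of the Frobenius module} \label{shtukas}

It remains to prove Theorem \ref{kernel}. After a constant twist we may assume that
$\det(\sigma)$ has finite order.

\ssec{}

The first step is to reduce the level.

\begin{lem}
There is a finite Galois extension $K'$ of $K$, with field of constants $k$, such that
$\sigma'=\sigma|_{G_{K'}}$ is geometrically irreducible and has unipotent local monodromy
at all places.
\end{lem}

\begin{proof}
For each place $v$ where $\sigma$ is ramified, choose a finite Galois extension $E_v$ of
$K_v$ over which the inertia acts unipotently.

Let $\zeta$ be a primitive $r$-th root of unity, and let $\Pi$ be the image of $G_K$ under
$\sigma\oplus\zeta^{\deg}$. It is a compact $\ell$-adic Lie group, so its Frattini quotient
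is finite (\cite{Se}, Sect. 10.6). Choose a finite set $\Sigma$ of unramified places, whose
degrees have no common factor, and whose Frobenius elements meet all conjugacy classes of
this quotient.

By weak approximation and Krasner's lemma, there is a separable polynomial over $K$ which
splits over $K_v$ for $v\in\Sigma$, and whose splitting field over $K_v$ contains $E_v$ for
each ramified $v$. Let $K'$ be its splitting field. The places in $\Sigma$ split completely
in $K'$. Hence the field of constants of $K'$ is $k$, and $G_{K'}$ surjects onto $\Pi$.

Thus $\sigma'$ is irreducible and, like $\sigma$, it is not isomorphic to any of its twists
by $(\zeta^j)^{\deg}$ with $\zeta^j\neq 1$. So it is not induced from a proper extension of
constants, i.e., it is geometrically irreducible.
\end{proof}

Let $X'$ be the curve with function field $K'$, and put $G=\on{Gal}(K'/K)$. Let $N\subset X'$
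be the {\it reduced} subscheme on which $\sigma'$ is ramified. It is $G$-stable. Let $K_N$ be
the corresponding principal congruence subgroup of $GL_r({\mathbb A}_{K'})$.

Fix an id\`ele $a$ of $K'$ of degree $1$. Twisting $\sigma$ by a constant character of
finite order, we may assume that the central character of the cuspidal representation
attached to $\sigma'$ is trivial on $a$.

\ssec{Shtukas}

We regard $\eta=\on{Spec}L(X)$ as a point of $X\times X$, with $L$ coming from the first
factor. Let $L'$ be the perfect closure of $K'$. We have the $G$-covers
$$\eta'=\on{Spec}L'(X')\ \longrightarrow\ \eta''=\on{Spec}L'(X)\ \longrightarrow\ \eta.$$
The Galois group of $\eta'$ is that of the generic point of $X'\times X'$.

Let $\cC^d$ be the fiber at $\eta'$ of the stack of Drinfeld shtukas on $X'$, of rank $r$ and
degree $d$, with level structure $N$. It is a smooth separated Deligne--Mumford stack of
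dimension $2r-2$, acted on by $GL_r(\cO_N)$. It is the union of the open substacks of finite
type $\cC^{d,\mu}$, on which the Harder--Narasimhan polygon is bounded by $\mu$.

Following Lafforgue, we call a representation of $G_{\eta'}$ {\it negligible} if each of its
irreducible constituents occurs in some $\rho_1\boxtimes\rho_2$, where $\rho_1$ and $\rho_2$
are representations of $G_{K'}$ of dimension $<r$. We will use the following results
of \cite{Laf}.

\begin{thm}[L.~Lafforgue] \label{Lafforgue}
For sufficiently convex polygons $\mu'\leq\mu$ we have:

\smallskip

\noindent{\em (1)} The stack $\cC^{d,\mu}$ is dense and open in a smooth proper stack
$Y^{d,\mu}$ over $\eta'$, and the cohomology of the complement is negligible.

\smallskip

\noindent{\em (2)} The map $H^*_c(\cC^{d,\mu'}/\eta')\to H^*_c(\cC^{d,\mu}/\eta')$ has
negligible kernel and cokernel.

\smallskip

\noindent{\em (3)} Up to negligible ones, the representations
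$$\bigoplus_{d=0}^{r-1}H^*_c(\cC^{d,\mu}/\eta')\quad\text{and}\quad
\bigoplus_\pi\,\pi^{K_N}\otimes(\sigma_\pi\boxtimes\sigma_\pi^\vee)(1-r)$$
of $GL_r(\cO_N)\times G_{\eta'}$ have the same composition factors. Here $\pi$ runs over the
cuspidal representations of $GL_r({\mathbb A}_{K'})$ whose central character is trivial on
$a$, and $\sigma_\pi$ corresponds to $\pi$.
\end{thm}

In (1), the stack $Y^{d,\mu}$ is obtained from the stack of iterated shtukas by base change
to a resolution of the local model of the level structure. This resolution is constructed,
for levels without multiplicities, in \cite{Laf}, Sect. III.3. This is the reason for passing
to $X'$. By \cite{Laf}, Sect. VI.2, the boundary strata have negligible cohomology with
coefficients in any complex pulled back from the local model, and the second half of (1)
follows by proper base change. For (2) and (3), see \cite{Laf}, Sect. VI.2 and
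Th\'eor\`eme VI.27.

\ssec{The quotient category}

Choose a non-zero effective $G$-invariant divisor $D$ on $X'$, disjoint from $N$, and put
$n=r\cdot\deg(D)$. Tensoring with $\cO(D)$ identifies $\cC^d$ with $\cC^{d+n}$. Set
$$\cC=\coprod_{d\in\ZZ/n}\cC^d,$$
and define $\cC^\mu$ and $Y^\mu$ similarly. Unless another base is indicated, from now on
these are regarded as stacks over $\eta$.

The finite group $\Delta=GL_r(\cO_N)\rtimes G$ acts on $\cC$ over $\eta$, preserving each
$\cC^{d,\mu}$. Here $G$ acts by transport of structure, covering its diagonal action on
$\eta'$. The partial Frobenius along the second factor (\cite{Dr2}; \cite{Laf}, Chap. I) is
a finite universal homeomorphism
$$u:\cC\to F^*\cC.$$
It commutes with $\Delta$, and it shifts $d$ by a fixed $\epsilon\in\{1,-1\}$.

\medskip

Call a representation of $G_\eta$ negligible if its restriction to $G_{\eta'}$ is. These
representations form a Serre subcategory, which is preserved by $F^*$ and contains the
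representations induced from negligible ones. Let $\cQ$ be the quotient category.

By Theorem \ref{Lafforgue}(2), the system of the $H^*_c(U)$, where $U$ runs over the open
substacks of finite type of $\cC^d$, has a colimit $\HH^d$ in $\cQ$. It is represented by
$H^*_c(\cC^{d,\mu})$ for any sufficiently convex $\mu$. So $\Delta$ acts on $\HH^d$, and $u$
induces $\Delta$-equivariant isomorphisms
$$u^*:F^*\HH^{d+\epsilon}\to\HH^d.$$
Put $\HH=\oplus_d\HH^d$. By Theorem \ref{Lafforgue}(1), we have $\HH\simeq H^*(Y^\mu)$ in $\cQ$.

Fix sufficiently convex polygons $\mu'\leq\mu$ with $u^{-1}(F^*\cC^{\mu'})\subset\cC^\mu$, and
put $Y=Y^\mu$.

\begin{lem} \label{graph}
For every $\varepsilon\in\Qb[\Delta]$ there is a cycle on $Y\times F^*Y$ such that the induced
map $F^*H^*(Y)\to H^*(Y)$ equals $\varepsilon\circ u^*$ in $\cQ$.
\end{lem}

\begin{proof}
By linearity, it suffices to treat $v^*$, where $v$ is the composition of $u$ with an element
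of $\Delta$. Put $U_2=F^*\cC^{\mu'}$ and $U_1=v^{-1}(U_2)\subset\cC^\mu$, and take the closure of
the graph of $v:U_1\to U_2$.

The graph is proper over $U_2$, so it is closed in $Y\times U_2$. Hence, for
$\alpha\in H^*_c(U_2)$, our cycle takes the image of $\alpha$ in $H^*(F^*Y)$ to the image of
$v^*(\alpha)\in H^*_c(U_1)$ in $H^*(Y)$. This proves the lemma, because
$H^*_c(U_2)\to H^*(F^*Y)$ is an isomorphism in $\cQ$.
\end{proof}

\ssec{The idempotent}

Let $\on{St}$ be the Steinberg representation of $GL_r(\cO_N)=\prod_{v\in N}GL_r(k(v))$. Let
$\varepsilon_1$ be the product of the central idempotent of $\on{St}$ and the average over
the upper triangular subgroup. (If $N$ is empty, $\varepsilon_1=1$.) This idempotent has rank
one on $\on{St}$, it kills the other irreducible representations, and it commutes with $G$.
Set
$$\varepsilon=\varepsilon_1\cdot|G|^{-1}\sum_{g\in G}g.$$

Let $\Phi:F^*H^*(Y)\to H^*(Y)$ be given by Lemma \ref{graph} for this $\varepsilon$. We will
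show that the algebraic Frobenius module $(H^*(Y),\Phi)$ satisfies
Definition \ref{isolates} with $A=\sigma^\vee$.

\medskip

By Theorem \ref{Lafforgue}, the constituents of $H^*(Y/\eta')$ over $\ol L(X')$ are pulled back
from $\ol k(X')$. Since $H^*(Y)$ is induced from $H^*(Y/\eta')$, condition (a) follows.

\ssec{}

Let us say that an irreducible representation of $G_\eta$ is {\it of type $A$} if its
restriction to $\ol L(X)$ contains $A$. As $A$ is geometrically irreducible, such a
representation has the form $\rho\boxtimes A$, where $\rho$ is an irreducible representation
of $G_L$. For any representation $H$, let $m(H)$ be the direct sum of these $\rho$ over all the
composition factors of $H$ of type $A$. We use the same notation over $\eta''$, and over
$\eta'$ with $A$ replaced by $\sigma'{}^\vee$.

We have $m(F^*H)\simeq m(H)$. If $H$ is negligible, then $m(H)=0$, because $\sigma'{}^\vee$ is
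geometrically irreducible of rank $r$. So $m$ is defined on the objects of $\cQ$.

\begin{prop} \label{multiplicity}
There is a character $\chi$ of $G$ such that for all $d$
$$m(\varepsilon\HH^d)\simeq\tau:=(\sigma\otimes\chi)(1-r).$$
\end{prop}

\begin{proof}
We first compute over $\eta'$. In Theorem \ref{Lafforgue}(3), a representation $\pi$
contributes to $m$ only if $\sigma_\pi$ is a constant twist $\sigma'\otimes\xi^{\deg}$. The
condition on the central character means that $\xi^r=1$. This gives $r$ distinct
representations $\pi$, and for each of them
$\sigma_\pi\boxtimes\sigma_\pi^\vee\simeq\sigma'\boxtimes\sigma'{}^\vee$.

We claim that $\varepsilon_1\pi^{K_N}$ is one-dimensional for these $\pi$. By local-global
compatibility (\cite{Laf}, Corollaire VII.5), $\pi_v$ is unramified for $v\notin N$, and it has
an Iwahori-fixed vector for $v\in N$. Being generic, $\pi_v$ is then the full parabolic
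induction of an unramified twist of the Steinberg representation of a Levi subgroup
(\cite{Ze}, Theorem 9.7). So its invariants under the first congruence subgroup are
parabolically induced from the Steinberg representation of a Levi subgroup of $GL_r(k(v))$.
By Frobenius reciprocity, they contain the Steinberg representation exactly once. This proves
the claim, and we obtain
\begin{equation} \label{count}
\bigoplus_{d=0}^{r-1}m\bigl(\varepsilon_1H^*_c(\cC^{d,\mu}/\eta')\bigr)
\simeq\sigma'(1-r)^{\oplus r}.
\end{equation}

The cohomology over $\eta''$ is induced from the cohomology over $\eta'$. By Frobenius
reciprocity for the cover $X'_{\ol L}\to X_{\ol L}$, this induction does not change $m$.
So \eqref{count} holds with $\eta''$ in place of $\eta'$.

Next, $\cC^{d,\mu}\times_\eta\eta''$ is a disjoint union of $|G|$ pieces. They are preserved by
$GL_r(\cO_N)$, they are permuted simply transitively by $G$, and one of them is $\cC^{d,\mu}$
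regarded over $\eta''$. Therefore,
$$\varepsilon H^*_c(\cC^{d,\mu}/\eta)|_{G_{\eta''}}\simeq
\varepsilon_1H^*_c(\cC^{d,\mu}/\eta'').$$
Hence the restriction of $\oplus_{d=0}^{r-1}\,m(\varepsilon\HH^d)$ to $G_{L'}$ is
$\sigma'(1-r)^{\oplus r}$.

The isomorphisms $u^*$ show that $m(\varepsilon\HH^d)$ does not depend on $d$. So it is a
representation of $G_L$ that restricts to $\sigma'(1-r)$. Since $\sigma'$ is irreducible, it
differs from $\sigma(1-r)$ by a character of $G$.
\end{proof}

\ssec{Verification of condition (b)}

Let $\cQ_A$ be the quotient of $\cQ$ by the objects $H$ with $m(H)=0$. In $\cQ_A$ we have
$$(H^*(Y),\Phi)\simeq(\varepsilon\HH,u^*)\oplus((1-\varepsilon)\HH,0).$$
By Proposition \ref{multiplicity}, in this category $\varepsilon\HH\simeq(\tau\boxtimes A)\otimes R$,
where $R=\oplus_{d\in\ZZ/n}R_d$ is a sum of lines. By Schur's lemma,
$u^*=\Phi_\can\otimes\varphi$, where $\varphi$ is an automorphism of $R$ that permutes the lines
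$R_d$ cyclically. Such an automorphism has $n$ distinct non-zero eigenvalues $c_1,\dots,c_n$.

\medskip

Now let $(H',\Phi')$ be an invertible composition factor of $(H^*(Y),\Phi)$. The representation
$H'$ is semisimple, and the sum of its constituents of type $A$ is stable under $\Phi'$. So
either none of its constituents is of type $A$, or all of them are.

In the first case $\ol{H'}$ does not contain any constant twist of $A$. As for the second case,
the projection to $\cQ_A$ is fully faithful on direct sums of irreducible representations of
type $A$. Hence, by the Jordan--H\"older theorem, the factors of this kind are exactly
$$(\tau\boxtimes A,\ c_i\,\Phi_\can),\qquad i=1,\dots,n,$$
each occurring once. The corresponding Weil sheaves are multiples of the pairwise
non-isomorphic sheaves $A\otimes c_i^{\deg}$.

Thus condition (b) holds with $c=c_1$, and $(H^*(Y),\Phi)$ isolates
$\tau=(\sigma\otimes\chi)(1-r)$. This proves Theorem \ref{kernel}, and with it
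Theorem \ref{main}. \qed

\begin{thebibliography}{EHKV}

\bibitem[De]{De} P.~Deligne, {\it La conjecture de Weil. II},
Publ. Math. IH\'ES {\bf 52} (1980), 137--252.

\bibitem[Dr1]{Dr1} V.~Drinfeld, {\it Elliptic modules},
Math. USSR Sbornik {\bf 23} (1974), 561--592.

\bibitem[Dr2]{Dr2} V.~Drinfeld, {\it Varieties of modules of $F$-sheaves},
Funct. Anal. Appl. {\bf 21} (1987), 107--122.

\bibitem[Dr3]{Dr3} V.~Drinfeld, {\it On the pro-semisimple completion of the fundamental
group of a smooth variety over a finite field}, Adv. Math. {\bf 327} (2018), 708--788.

\bibitem[EG]{EG} D.~Edidin and W.~Graham, {\it Equivariant intersection theory},
Invent. Math. {\bf 131} (1998), 595--634.

\bibitem[EHKV]{EHKV} D.~Edidin, B.~Hassett, A.~Kresch and A.~Vistoli,
{\it Brauer groups and quotient stacks}, Amer. J. Math. {\bf 123} (2001), 761--777.

\bibitem[GT]{GT} R.~Guralnick and P.~H.~Tiep, {\it Decompositions of small tensor powers
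and Larsen's conjecture}, Represent. Theory {\bf 9} (2005), 138--208.

\bibitem[IT]{IT} L.~Illusie and M.~Temkin, {\it Expos\'e X. Gabber's modification theorem
(log smooth case)}, Ast\'erisque {\bf 363--364} (2014), 167--212.

\bibitem[Ka]{Ka} N.~Katz, {\it Moments, monodromy, and perversity},
Ann. of Math. Studies {\bf 159}, Princeton, 2005.

\bibitem[KM]{KM} N.~Katz and W.~Messing, {\it Some consequences of the Riemann hypothesis
for varieties over finite fields}, Invent. Math. {\bf 23} (1974), 73--77.

\bibitem[Laf]{Laf} L.~Lafforgue, {\it Chtoucas de Drinfeld et correspondance de Langlands},
Invent. Math. {\bf 147} (2002), 1--241.

\bibitem[Laf2]{Laf2} L.~Lafforgue, {\it Chtoucas de Drinfeld, formule des traces
d'Arthur-Selberg et correspondance de Langlands}, Proc. ICM (Beijing, 2002), Vol. I,
383--400.

\bibitem[Lan]{Lan} R.~Langlands, {\it Automorphic representations, Shimura varieties, and
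motives. Ein M\"archen}, Proc. Sympos. Pure Math. {\bf 33}, Part 2 (1979), 205--246.

\bibitem[LRS]{LRS} G.~Laumon, M.~Rapoport and U.~Stuhler, {\it ${\mathcal D}$-elliptic
sheaves and the Langlands correspondence}, Invent. Math. {\bf 113} (1993), 217--338.

\bibitem[Mi]{Mi} J.~Milne, {\it Motives over finite fields},
Proc. Sympos. Pure Math. {\bf 55}, Part 1 (1994), 401--459.

\bibitem[RS]{RS} T.~Richarz and J.~Scholbach, {\it The intersection motive of the moduli
stack of shtukas}, Forum Math. Sigma {\bf 8} (2020), e8.

\bibitem[Sch]{Sch} A.~Scholl, {\it Motives for modular forms},
Invent. Math. {\bf 100} (1990), 419--430.

\bibitem[Se]{Se} J.-P.~Serre, {\it Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[Ta]{Ta} J.~Tate, {\it Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un
corps fini (d'apr\`es T.~Honda)}, S\'eminaire Bourbaki, Exp. 352 (1968).

\bibitem[Ze]{Ze} A.~Zelevinsky, {\it Induced representations of reductive $p$-adic
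groups. II}, Ann. Sci. \'Ecole Norm. Sup. {\bf 13} (1980), 165--210.

\end{thebibliography}

\end{document}
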